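# The endpoint bound $O(n^{-7/6})$ for Heilbronn's triangle problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any $n$ points in the unit square span a triangle of area $O(n^{-7/6})$. The best previous bound was $n^{-7/6+o(1)}$. We also prove that among any $N$ points in the square, each with a line through it, some point lies within $O((\log N/N)^{2/3})$ of the line of another point. The main tool is an explicit positive definite kernel on point–line pairs that is nonpositive away from incidences.

## 1. Introduction

Let $\Delta(n)$ be the least number such that any $n$ points in $[0,1]^2$ include three spanning a triangle of area at most $\Delta(n)$. After work of Roth [R1, R2] and Schmidt [S], Komlós, Pintz and Szemerédi [KPS] proved $\Delta(n)\le n^{-8/7+o(1)}$. Cohen, Pohoata and Zakharov improved this to $n^{-8/7-1/2000}$ in [CPZ1], and then to
$$\Delta(n)\le n^{-7/6+o(1)}$$
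in [CPZ2]. To our knowledge this is the best previous bound (see [P, §1]), even for the homogeneous sets of [CPZ1, Theorem 1.2]. We remove the factor $n^{o(1)}$ entirely.

**Theorem 1.** *There is an absolute constant $C$ such that $\Delta(n)\le Cn^{-7/6}$ for all $n\ge3$.*

The exponent $7/6$ is unchanged. Pohoata's conjecture that it can be increased [P, Conjecture 6.1] is not settled here.

Throughout, $X\lesssim Y$ means $X\le CY$ with an absolute constant $C$. All our constants are effective. The bound in [CPZ2] comes from a lower bound for incidences, which we also sharpen.

**Theorem 2.** *Let $p_1,\dots,p_N\in[0,1]^2$, let $\ell_i$ be a line through $p_i$, and let $0<\delta\le1$. Then*
$$\#\{(i,j):\operatorname{dist}(p_i,\ell_j)\le\delta\}\gtrsim\frac{\delta^{3/2}N^2}{\log(2/\delta)}.$$
*In particular, if $N\ge2$, then $\operatorname{dist}(p_i,\ell_j)\lesssim(\log N/N)^{2/3}$ for some $i\ne j$.*

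The previous bounds were $c_\varepsilon\delta^{3/2+\varepsilon}N^2$ and $C_\varepsilon N^{-2/3+\varepsilon}$ [CPZ2, Corollaries 1.3 and 1.2]. Pohoata [P, Theorem 1.1] showed that the exponent $2/3$ is optimal.

For Theorem 1 we need a version in which the loss depends only on how well the points are spread out.

**Theorem 3.** *In the setting of Theorem 2, suppose that $\operatorname{dist}(p_i,\ell_j)\ge\delta$ and $|p_i-p_j|\ge r>0$ for all $i\neq j$. Then*
$$N\lesssim\delta^{-3/2}\log^{30}\Big(2+\frac1{Nr^2}\Big).$$

**Method.** On each line we put a weight with a power singularity at its marked point, and we expand a fractional Sobolev energy of the sum of these weighted lines. When the two exponents are matched, a contour integral shows that the interaction of two lines is nonpositive unless one passes near the marked point of the other. This gives Proposition 5, the main new ingredient, and Theorem 2 follows at once. For Theorem 3 we vary the exponent and combine Proposition 5 with a high–low inequality.

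The use of a positive definite kernel with a sign condition follows Delsarte's method [D]. The space of point–line pairs, its anisotropic boxes, and the reduction from triangles to such pairs come from [CPZ2]. Proposition 8 is a localized form of the high–low inequality of [R2, GSW, CPZ1]. We prove everything that we use from these sources.

## 2. Flags

A *flag* $\omega=(x,y,c)\in\mathbb R^3$ consists of the point $(x,y)$ and the line $\ell_\omega(\xi)=y+c(\xi-x)$. To an ordered pair $(\omega,\omega')$ we attach the quantities
$$a=x'-x,\qquad b=c'-c,\qquad s=y'-\ell_\omega(x'),\qquad s'=s-ab.$$
Then $\ell_{\omega'}(\xi)-\ell_\omega(\xi)=s+b(\xi-x')$. Reversing the pair replaces $(a,b,s)$ by $(-a,-b,-s')$. The distance from $(x',y')$ to $\ell_\omega$ is at most $|s|$.

In Theorems 2 and 3 we may keep at least a quarter of the point–line pairs and apply a symmetry of the square, so that all slopes lie in $[0,1]$. We therefore fix a list of $N$ flags in $[0,1]^3$, with repetitions allowed.

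Let $I(u,w,h)$ be the proportion of the $N^2$ ordered pairs that satisfy
$$|a|\le u,\qquad |b|\le w,\qquad |s|\le h.$$

**Lemma 4.** *If $u\le U$, $w\le W$, $uw\le h\le H$ and $UW\le H$, then*
$$I(U,W,H)\lesssim\frac{UWH}{uwh}\,I(u,w,h).$$

*Proof.* Write $\omega\sim\omega'$ if $|a|\le U$, $|b|\le W$ and $\min(|s|,|s'|)\le H$. This relation is symmetric and implies $|s|\le2H$.

Fix $\omega$, and describe its neighbours by their coordinates $(a,b,s)$. Cover the range of $(a,b)$ by a grid of $u\times w$ rectangles. Within a rectangle with centre $(a_0,b_0)$, classify the neighbours by which interval of a grid of spacing $h/2$ contains $s-b_0(a-a_0)\in[-3H,3H]$. This gives at most $M$ classes, where $M\lesssim UWH/(uwh)$.

Two neighbours $(a_1,b_1,s_1)$ and $(a_2,b_2,s_2)$ form a pair with coordinates
$$\big(a_2-a_1,\ b_2-b_1,\ s_2-s_1-b_1(a_2-a_1)\big).$$
If they are in the same class, the last coordinate has absolute value at most $h/2+uw/2\le h$. So this pair is counted by $I(u,w,h)$.

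Let $f(\omega)\ge1$ be the number of pairs $(\omega,\cdot)$ counted by $I(u,w,h)$. On each class, $f$ is at least the size of that class, so $\sum_{\omega':\,\omega'\sim\omega}1/f(\omega')\le M$. By symmetry and the inequality $t+1/t\ge2$,
$$N^2I(U,W,H)\le\sum_{\omega\sim\omega'}\frac{f(\omega)}{f(\omega')}\le M\sum_\omega f(\omega)=MN^2I(u,w,h).\qquad\square$$

For integers $i,j\ge0$ and $m\ge i+j$, define
$$B(i,j;m)=2^{m+(i+j)/2}I(2^{-i},2^{-j},2^{-m}),\qquad e(i,j)=B(i,j;i+j).$$
All sums over $i,j$ below are over nonnegative integers. Since $I(1,1,2)=1$, Lemma 4 gives
$$e(0,0)\gtrsim1.\tag{1}$$

## 3. The positivity inequality

**Proposition 5.** *For $0\le\varepsilon\le1/4$ and every integer $m\ge0$,*
$$\sum_{i+j\le m}2^{\varepsilon(i-j)}e(i,j)\lesssim\sum_{i+j\le m}2^{\varepsilon(i-j)}B(i,j;m).$$

Put $\theta=\frac12+\varepsilon\in[\frac12,\frac34]$. All estimates in this section are uniform in $\theta$. Define the fractional Laplacian
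$$\mathcal Lf(t)=\int_{\mathbb R}\big(f(t)-f(t+v)\big)|v|^{\theta-2}\,dv.$$

### 3.1. An exact identity

**Lemma 6.** *Let $p<q$ and $F(t)=|t-p|^{-\theta}|t-q|^{-\theta}$. If $p<t<q$, then $\mathcal LF(t)=0$. If $t\notin[p,q]$ and $D=\max(|t-p|,|t-q|)$, then*
$$-\mathcal LF(t)=4\sin^2\frac{\pi\theta}2\int_0^\infty v^{-\theta}(v+q-p)^{-\theta}(v+D)^{\theta-2}\,dv.$$

*Proof.* Translate so that $t=0$. On the upper half-plane, using principal branches, put
$$g(z)=(1-z/p)^{-\theta}(1-z/q)^{-\theta},\qquad G(z)=(g(z)-1)(z/\mathrm i)^\theta z^{-2}.$$
The holomorphic function $G$ is $O(|z|^{\theta-2})$ at infinity and $O(|z|^{\theta-1})$ at $0$. Its singularities at $p$ and $q$ have order $\theta<1$. Cauchy's theorem therefore gives $\int_{\mathbb R}G=0$.

For real $v$, let $\nu(v)\in\{0,1,2\}$ count how many of $p,q$ lie between $0$ and $v$. The boundary values are
$$g(v)=\frac{F(v)}{F(0)}e^{\mathrm i\pi\theta\nu(v)\operatorname{sgn}v},\qquad (v/\mathrm i)^\theta=|v|^\theta e^{-\mathrm i(\pi\theta/2)\operatorname{sgn}v}.$$
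Taking real parts gives
$$\int_{\mathbb R}\Big(F(v)\cos\big(\pi\theta(\nu(v)-\tfrac12)\big)-F(0)\cos\tfrac{\pi\theta}2\Big)|v|^{\theta-2}\,dv=0.$$
The first cosine equals $\cos\frac{\pi\theta}2$ when $\nu\in\{0,1\}$. It equals $(1-4\sin^2\frac{\pi\theta}2)\cos\frac{\pi\theta}2$ when $\nu=2$. Hence
$$-\mathcal LF(0)=4\sin^2\frac{\pi\theta}2\int_{\{\nu=2\}}F(v)|v|^{\theta-2}\,dv.$$
The set $\{\nu=2\}$ is empty if $p<0<q$. Otherwise it is the ray beyond the farther of $p$ and $q$. $\square$

### 3.2. The kernel

Fix a smooth, even, nonnegative function $\psi_0$ supported in $[-1,1]$, with integral $1$ and $\widehat{\psi_0}\ge0$. For $\eta>0$, put $\psi(t)=\eta^{-1}\psi_0(t/\eta)$ and $\varphi=\mathcal L\psi$. The even function $\varphi$ is positive definite, because
$$\widehat\varphi(\zeta)=\widehat\psi(\zeta)\int(1-\cos\zeta v)|v|^{\theta-2}\,dv\ge0.$$
Directly from the definition,
$$|\varphi(t)|\lesssim\max(\eta,|t|)^{\theta-2}.\tag{2}$$

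For two flags with $ab\ne0$, define
$$K(\omega,\omega')=\int_{\mathbb R}|\xi-x|^{-\theta}|\xi-x'|^{-\theta}\,\varphi\big(\ell_{\omega'}(\xi)-\ell_\omega(\xi)\big)\,d\xi.\tag{3}$$
This kernel is symmetric. Changing variables gives
$$K=\int|\zeta|^{-\theta}|\zeta+a|^{-\theta}\varphi(s+b\zeta)\,d\zeta
=|b|^{2\theta-1}\int|t-s|^{-\theta}|t-s'|^{-\theta}\varphi(t)\,dt.\tag{4}$$

In the rest of this section, $u$ and $w$ range over the integer powers of $2$.

**Lemma 7.** *Suppose $ab\neq0$.*

1. *If $\min(|s|,|s'|)>\eta$, then $K\le0$.*
2. *If $|s|>\eta+|ab|$, then*
$$-K\gtrsim\sum_{2u\ge|a|,\ 2w\ge|b|,\ 2uw\ge|s|}u^{-1-\theta}w^{\theta-2}.$$
3. *If $\min(|s|,|s'|)\le\eta$, then*
$$|K|\lesssim\eta^{-1}\sum_{u\ge|a|,\ w\ge|b|,\ uw\ge\eta}u^{-\theta}w^{\theta-1}.$$

*Proof.* Let $F(t)=|t-s|^{-\theta}|t-s'|^{-\theta}$.

*Part 1.* Here $F$ is locally integrable and is smooth near the support of $\psi$. Thus $\int F\,\mathcal L\psi=\int\psi\,\mathcal LF$. To see this, restrict the integral defining $\mathcal L$ to $|v|>\rho$, apply Fubini's theorem, and let $\rho\to0$. The claim now follows from (4) and Lemma 6.

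*Part 2.* The numbers $s,s'$ lie outside $[-\eta,\eta]$ and on the same side of it. Both are within $2|s|$ of every point of that interval. Arguing as in Part 1 and substituting $v=|b|\zeta$ in Lemma 6, we get
$$-K\ge2\int_0^\infty\zeta^{-\theta}(\zeta+|a|)^{-\theta}(|b|\zeta+2|s|)^{\theta-2}\,d\zeta
\gtrsim\sum_{2u\ge|a|}u^{1-2\theta}\max(|b|u,|s|)^{\theta-2}.$$
This is comparable to the asserted sum, as one sees by summing the geometric series in $w$.

*Part 3.* By symmetry, assume $|s|\le\eta$. Suppose first that $|ab|\ge\eta/2$. Since $|s-s'|=|ab|$,
$$F(t)\lesssim|ab|^{-\theta}\big(|t-s|^{-\theta}+|t-s'|^{-\theta}\big).$$
By (2), $\int|t-p|^{-\theta}|\varphi(t)|\,dt\lesssim\eta^{-1}$ uniformly in $p$. So $|K|\lesssim\eta^{-1}|a|^{-\theta}|b|^{\theta-1}$. This is comparable to the term with $2|a|\le u<4|a|$ and $|b|\le w<2|b|$.

Now suppose that $|ab|<\eta/2$, and put $T=\eta/|b|>2|a|$. By (2) and (4),
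$$|K|\lesssim\eta^{\theta-2}\int|\zeta|^{-\theta}|\zeta+a|^{-\theta}\max(1,|\zeta|/T)^{\theta-2}\,d\zeta.$$
The range $|\zeta|\le2|a|$ contributes $O(|a|^{1-2\theta})$ to the integral, and the range $|\zeta|\ge T$ contributes $O(T^{1-2\theta})$. In between, the integrand is $O(|\zeta|^{-2\theta})$. Therefore
$$|K|\lesssim\eta^{\theta-2}\sum_{|a|\le u\le T}u^{1-2\theta}.$$
These are exactly the terms of the asserted bound with $w=\eta/u$. $\square$

### 3.3. Proof of Proposition 5

Put $h=2^{-m}$, $\eta=h/16$, and $\mathcal D=\{(u,w):u,w\le1,\ uw\ge h\}$. We must show that $S\lesssim R$, where
$$S=\sum_{\mathcal D}u^{-1-\theta}w^{\theta-2}I(u,w,uw),\qquad R=h^{-1}\sum_{\mathcal D}u^{-\theta}w^{\theta-1}I(u,w,h).$$

**Step 1: positivity.** Choose $\omega=(x,y,c)$ uniformly from our list. Set $\tilde\omega=(x+\alpha,y,c+\beta)$, where $\alpha,\beta$ are independent and uniform in $[-\eta,\eta]$. Let $(\omega',\tilde\omega')$ be an independent copy of $(\omega,\tilde\omega)$. Tildes denote quantities attached to the pair $(\tilde\omega,\tilde\omega')$. Almost surely $\tilde a\tilde b\ne0$, and always
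$$|\tilde a-a|,\,|\tilde b-b|\le2\eta,\qquad|\tilde s-s|,\,|\tilde s'-s'|\le4\eta,\qquad|\tilde a\tilde b|\le|ab|+5\eta.\tag{5}$$

For each fixed $\xi$, the integrand in (3) for $(\tilde\omega,\tilde\omega')$ has nonnegative expectation, because $\varphi$ is positive definite and the two flags are independent and identically distributed.

The expectation of its absolute value is $O_\eta((1+|\xi|)^{-1-2\theta})$. For $|\xi|\le3$ this follows by averaging over $\alpha,\alpha'$. For $|\xi|>3$ it follows by averaging over $\beta$ and using $\varphi\in L^1$.

By Fubini's theorem, $\tilde K=K(\tilde\omega,\tilde\omega')$ is integrable and $\mathbb E\tilde K\ge0$. Its negative and positive parts therefore satisfy
$$\mathbb E\tilde K_-\le\mathbb E\tilde K_+.\tag{6}$$

**Step 2: the positive part.** Put $u^*=\min(1,\max(4u,h))$, and define $w^*$ in the same way. If $uw\ge\eta$, then $(u^*,w^*)\in\mathcal D$. By (5), the conditions
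$$|\tilde a|\le u,\qquad|\tilde b|\le w,\qquad\min(|\tilde s|,|\tilde s'|)\le\eta$$
imply $|a|\le u^*$, $|b|\le w^*$ and $\min(|s|,|s'|)\le h$. The latter event has probability at most $2I(u^*,w^*,h)$.

Given $\omega,\omega'$, the probability that $|\tilde a|\le u$ and $|\tilde b|\le w$ is at most $\min(1,u/\eta)\min(1,w/\eta)$. Parts 1 and 3 of Lemma 7 now give
$$\mathbb E\tilde K_+\lesssim h^{-1}\sum_{uw\ge\eta}u^{-\theta}\min(1,u/\eta)\;w^{\theta-1}\min(1,w/\eta)\;I(u^*,w^*,h).$$
For $\gamma\in[\frac14,\frac34]$ and dyadic $U\in[h,1]$, summing geometric series gives
$$\sum_{u:\,u^*=U}u^{-\gamma}\min(1,u/\eta)\lesssim U^{-\gamma}.$$
Applying this with $\gamma=\theta$ and with $\gamma=1-\theta$, we obtain $\mathbb E\tilde K_+\lesssim R$.

**Step 3: the negative part.** For $(u,w)\in\mathcal D$, let $I^\circ(u,w)$ be the proportion of all pairs that satisfy
$$|a|\le u,\qquad|b|\le w,\qquad h+|ab|<|s|\le uw.$$
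By (5), every perturbation of such a pair satisfies $|\tilde a|\le2u$, $|\tilde b|\le2w$ and $\eta+|\tilde a\tilde b|<|\tilde s|\le2uw$. Part 2 of Lemma 7, together with (6) and Step 2, gives
$$S^\circ:=\sum_{\mathcal D}u^{-1-\theta}w^{\theta-2}I^\circ(u,w)\lesssim\mathbb E\tilde K_-\lesssim R.$$

**Step 4: from $S^\circ$ to $S$.** Let $M$ be a large power of $2$, and let $(u,w)\in\mathcal D$. The implied constants in this step do not depend on $M$. If $uw\ge Mh$, two applications of Lemma 4 give
$$\begin{aligned}I(u,w,uw)&\lesssim M\,I(u/M,w,uw)\\
&\le M\,I^\circ(u,w)+M\,I(u/M,w,2uw/M)\\
&\lesssim M\,I^\circ(u,w)+M\,I(u/M,w,uw/M).\end{aligned}$$
Here $(u/M,w)\in\mathcal D$ and $Mu^{-1-\theta}=M^{-\theta}(u/M)^{-1-\theta}$. So these $(u,w)$ contribute $O(MS^\circ+M^{-1/2}S)$ to $S$.

If $h\le uw<Mh$, Lemma 4 gives
$$I(u,w,uw)\lesssim M^2I(h/w,w,h)\le M^2I(u,w,h).$$
So these $(u,w)$ contribute $O(M^2R)$ to $S$. In total,
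$$S\lesssim MS^\circ+M^{-1/2}S+M^2R.$$
Taking $M$ to be a sufficiently large absolute constant proves $S\lesssim R$. $\square$

### 3.4. Proof of Theorem 2

Choose $m$ with $\delta/2<2^{-m}\le\delta$. By (1) and Proposition 5 with $\varepsilon=0$,
$$1\lesssim\sum_{i+j\le m}2^{m+(i+j)/2}I(1,1,2^{-m})\lesssim(m+1)2^{3m/2}I(1,1,2^{-m}).$$
This is the first assertion.

For the second, take $\delta=C(\log N/N)^{2/3}$ with $C$ large. If $\delta>1$, the conclusion is trivial. Otherwise the first assertion gives more than $N$ pairs, so one of them has $i\ne j$. $\square$

## 4. A localized high–low inequality

**Proposition 8.** *For integers $i,j\ge 0$ and $i+j\le m\le J$,*
$$B(i,j;m)\lesssim2^{J+(i+j)/2}I(1,1,2^{-J})+\sum_{k=m}^J\sqrt{e(k-j,j)\,e(i,k-i)}.$$

*Proof.* Fix a smooth $\chi$ with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$. The function $\kappa(s)=\chi(s)-2\chi(2s)$ and all its derivatives have integral zero.

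**An estimate at one scale.** Let $\mu$ be a finitely supported positive measure on flags with $x,c\in[0,2]$. Let $\mu_1$ and $\mu_2$ be its images under the maps $(x,y,c)\mapsto(x,y)$ and $(x,y,c)\mapsto(c,y-cx)$. For $0<h\le1$, put $E_l=\sum_Q\mu_l(Q)^2$, where $Q$ runs over a grid of half-open squares of side $h/3$. We claim that
$$\Big|\iint h^{-1}\kappa(s/h)\,d\mu\,d\mu\Big|\lesssim h^{-3/2}\sqrt{E_1E_2}.\tag{7}$$

For $0\le l\le4$, put $\kappa_l(s)=h^{-1}\kappa^{(l)}(s/h)$ and
$$T_lg(x,y)=\iint\kappa_l(y-z-cx)\,g(c,z)\,dc\,dz.$$
The Fourier transform of $T_lg$ in $y$ is $\widehat{\kappa_l}(\zeta)\,\widehat g(\zeta x,\zeta)$. Since $|\widehat{\kappa_l}(\zeta)|\lesssim\min(1,h|\zeta|)$, Plancherel's theorem gives
$$\|T_l\|_{L^2\to L^2}\lesssim\sup_\zeta|\zeta|^{-1/2}|\widehat{\kappa_l}(\zeta)|\lesssim h^{1/2}.\tag{8}$$

For smooth $F$ and $t\in[t_0,t_0+\rho]$, we have
$$F(t)=\frac1\rho\int_{t_0}^{t_0+\rho}\Big(F(v)+\Big(\frac{v-t_0}\rho-1_{v>t}\Big)\rho F'(v)\Big)\,dv.$$
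Apply this in both variables on each grid square. For $l=1,2$ and all smooth $F$ on $\mathbb R^2$, we obtain
$$\int F\,d\mu_l=\sum_{\alpha\in\{0,1\}^2}\int f_{l,\alpha}\,(h\partial)^\alpha F,\qquad\text{where }|f_{l,\alpha}|\lesssim h^{-2}\mu_l(Q)\text{ on }Q.$$
In particular $\|f_{l,\alpha}\|_2\lesssim h^{-1}\sqrt{E_l}$, and the first coordinate is $O(1)$ on the support of $f_{l,\alpha}$.

The integral in (7) equals $\iint\kappa_0(y-z-cx)\,d\mu_1(x,y)\,d\mu_2(c,z)$. Insert the representations of $\mu_1$ and $\mu_2$. Each differentiated kernel is a sum of $O(1)$ terms, each a signed monomial in $h,x,c$ times some $\kappa_l(y-z-cx)$ with $l\le4$. The monomials can be absorbed into the functions $f_{1,\alpha}$ and $f_{2,\alpha'}$. So (8) proves (7).

Note that pairs counted by $E_1$ satisfy $|a|\le h$, $|b|\le2$, $|s|\le h$. Pairs counted by $E_2$ satisfy $|a|\le2$, $|b|\le h$, $|s|\le h$.

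**Localization.** Put $u=2^{-i}$ and $w=2^{-j}$. A *cell* is a set of flags of the form
$$\Omega=\{x\in[x_0,x_0+2u),\ c\in[c_0,c_0+2w)\},\qquad x_0\in u\mathbb Z,\ c_0\in w\mathbb Z.$$
Each flag lies in four cells, and each pair with $|a|\le u$ and $|b|\le w$ lies in a common cell. Summing over flags in our list, define
$$\Phi_k=(uw)^{-1/2}N^{-2}\sum_\Omega\sum_{\omega,\omega'\in\Omega}2^k\chi(2^ks).$$
Then $B(i,j;m)\le\Phi_m$ and $\Phi_{J+1}\lesssim2^{J+(i+j)/2}I(1,1,2^{-J})$.

Let $m\le k\le J$ and $t=2^{-k}$. Rescale each cell by
$$(x,y,c)\mapsto\Big(\frac{x-x_0}u,\ \frac{y-c_0x}{uw},\ \frac{c-c_0}w\Big).$$
This sends $(a,b,s)$ to $(a/u,\,b/w,\,s/(uw))$. Give each flag mass $1/N$ and apply (7) in each cell with $h=t/(uw)$. By Lemma 4,
$$\sum_\Omega E_1\le4I(t/w,2w,2t)\lesssim t^{3/2}e(k-j,j),\qquad\sum_\Omega E_2\le4I(2u,t/u,2t)\lesssim t^{3/2}e(i,k-i).$$
Cauchy–Schwarz over the cells now gives
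$$|\Phi_k-\Phi_{k+1}|\lesssim(uwh)^{-3/2}\sum_\Omega\sqrt{E_1E_2}\lesssim\sqrt{e(k-j,j)\,e(i,k-i)}.$$
Summing over $k$ finishes the proof. $\square$

## 5. Proof of Theorem 3

By decreasing $r$ if necessary, we may assume $Nr^2=2^{-L}$ with $L\ge1$. Choose an integer $J\ge1$ with $\delta/2\le2^{-J}<\delta$, and put
$$\lambda=2^{3J/2}/N.$$
We must show that $\lambda\gtrsim L^{-30}$.

The hypothesis gives $I(1,1,2^{-J})=1/N$. By (1) and Proposition 5 with $\varepsilon=0$ and $m=J$,
$$1\lesssim\sum_{i+j\le J}e(i,j)\lesssim J\lambda.\tag{9}$$
We are therefore done unless $\lambda\le1$ and $L\le J/10$, which we now assume. In particular, $r\le2^{-3J/4}$.

### 5.1. Consequences of separation

Let $h\le u$. For a fixed $\omega$, the points $(x',y')$ with $|a|\le u$ and $|s|\le h$ lie in an $O(u)\times O(h)$ rectangle. Since our points are $r$-separated,
$$I(u,w,h)\lesssim N^{-1}(1+u/r)(1+h/r).\tag{10}$$
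It follows that
$$B(i,j;m)\lesssim2^{L-(i-j)/2}\qquad(i+j\le m\le J/2).\tag{11}$$

Next we bound the fine scales in Proposition 8. Suppose $i+j\le J/20$ and $J/2<k\le J$. By (10),
$$e(k-j,j)\lesssim2^{3k/2}N^{-1}\big(1+2^{2j-2k}r^{-2}\big)\le\lambda2^{-3(J-k)/2}+2^{-J/20}.$$
Lemma 4 gives
$$I(2^{-i},2^{i-k},2^{-k})\lesssim4^{J-k}I(2^{-i},2^{i-J},2^{-J})=4^{J-k}/N.$$
Together with (9), this yields $e(i,k-i)\lesssim\lambda\min(2^{(J-k)/2},J)$. Hence
$$\sum_{J/2<k\le J}\sqrt{e(k-j,j)\,e(i,k-i)}\lesssim\lambda+J2^{-J/40}\sqrt{J\lambda}\lesssim\lambda,$$
where the last step uses $\sqrt{J\lambda}\lesssim J\lambda$, which follows from (9).

For $i+j\le m\le J/20$, Proposition 8 now gives
$$B(i,j;m)\lesssim\lambda+\Sigma(i,j;m),\qquad\Sigma(i,j;m):=\sum_{m\le k\le J/2}\sqrt{e(k-j,j)\,e(i,k-i)}.\tag{12}$$

From now on, let $0<\varepsilon\le1/(16L)$. For all $A>0$ and all real $d$,
$$2^{\varepsilon d}\min(A,2^{L-d/2})\le A^{1-2\varepsilon}2^{2\varepsilon L}\le2A^{1-2\varepsilon}.$$
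Using this to combine (11) with (12), and then (11) with (9), we get
$$2^{\varepsilon(i-j)}B(i,j;m)\lesssim\lambda^{1/2}+2^{\varepsilon(i-j)}\Sigma(i,j;m)\qquad(i+j\le m\le J/20),\tag{13}$$
$$2^{\varepsilon(i-j)}e(i,j)\lesssim J\lambda^{1/2}\qquad(i+j\le J/2).\tag{14}$$

### 5.2. A recursion in $\varepsilon$

Define
$$f_\varepsilon(i,j)=2^{\varepsilon(i-j)-\varepsilon^5(i+j)}e(i,j),\qquad Z(\varepsilon)=\sum_{i+j\le J/2}f_\varepsilon(i,j).$$
We claim that, for an absolute constant $C_0$,
$$Z(\varepsilon)\le C_0\Big(\varepsilon Z(\varepsilon/2)+\varepsilon^{-15}\lambda^{1/2}+2^{-1/\varepsilon}\Big).\tag{15}$$

Write $\tau=\varepsilon^5$. If $\tau J\le40$, then (14) gives $Z(\varepsilon)\lesssim J^3\lambda^{1/2}\lesssim\tau^{-3}\lambda^{1/2}$, and (15) holds. So assume $\tau J>40$.

By (14), the terms of $Z(\varepsilon)$ with $i+j>J/40$ contribute
$$O\big(J^32^{-\tau J/40}\lambda^{1/2}\big)=O\big(\tau^{-3}\lambda^{1/2}\big).$$
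For the remaining terms we have $2^{-\tau(i+j)}\le2\tau\sum_{i+j\le m\le J/20}2^{-\tau m}$. Multiply Proposition 5 by $\tau2^{-\tau m}$, sum over $0\le m\le J/20$, and apply (13). This gives
$$Z(\varepsilon)\lesssim\tau^{-3}\lambda^{1/2}+\tau\sum_{k\le J/2}\ \sum_{i+j\le k}(k-i-j+1)\,2^{\varepsilon(i-j)-\tau(i+j)}\sqrt{e(k-j,j)\,e(i,k-i)}.$$

Fix $k$. Let $d=k-2j$ and $d'=2i-k$ be the coordinate differences of the index pairs $(k-j,j)$ and $(i,k-i)$. Then $i-j=(d+d')/2$ and $k-i-j=(d-d')/2$. So the summand is at most
$$(1+|d|)2^{\tau|d|/2}\sqrt{f_\varepsilon(k-j,j)}\ \cdot\ (1+|d'|)2^{\tau|d'|/2}\sqrt{f_\varepsilon(i,k-i)}.$$
Extend the sum to all $0\le i,j\le k$, so that it becomes a square. Cauchy–Schwarz and $\sum_{d\in\mathbb Z}(1+|d|)^{-2}<\infty$ then give
$$Z(\varepsilon)\lesssim\tau^{-3}\lambda^{1/2}+\tau\sum_{i+j\le J/2}(1+|i-j|)^4\,2^{\tau|i-j|}f_\varepsilon(i,j).\tag{16}$$

We split the last term according to the value of $d=i-j$.

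*Terms with $d\le8/\varepsilon$.* We have $f_\varepsilon\le2^{\varepsilon d/2}f_{\varepsilon/2}$. Since $\tau\le\varepsilon/4$, in this range
$$\tau(1+|d|)^42^{\tau|d|+\varepsilon d/2}\lesssim\tau\varepsilon^{-4}=\varepsilon.$$
These terms contribute $O(\varepsilon Z(\varepsilon/2))$ to (16).

*Terms with $d>8/\varepsilon$.* Here $L\le d/8$ and $\varepsilon+\tau\le1/8$. So (11) gives $2^{\tau d}f_\varepsilon(i,j)\lesssim2^{-\tau(i+j)-d/4}$. These terms contribute at most a constant times
$$\tau\sum_{k\ge0}2^{-\tau k}\sum_{d>8/\varepsilon}(1+d)^42^{-d/4}\lesssim2^{-1/\varepsilon}.$$

This proves (15).

### 5.3. Conclusion

Take $\varepsilon_0=\gamma/L$, where $0<\gamma\le1/16$ and $C_0\gamma\le2^{-16}$. Iterating (15) $t$ times gives
$$Z(\varepsilon_0)\le2^{-16t}Z(2^{-t}\varepsilon_0)+C_0\sum_{l=0}^{t-1}2^{-16l}\Big(2^{15l}\varepsilon_0^{-15}\lambda^{1/2}+2^{-1/\gamma}\Big).$$
The finite sum $Z(\varepsilon)$ stays bounded as $\varepsilon\to0$. Letting $t\to\infty$, we obtain
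$$e(0,0)\le Z(\varepsilon_0)\le2C_0\big(\gamma^{-15}L^{15}\lambda^{1/2}+2^{-1/\gamma}\big).$$
By (1), we can choose the absolute constant $\gamma$ so small that $2C_02^{-1/\gamma}\le e(0,0)/2$. Then $\lambda\gtrsim L^{-30}$, as required. $\square$

## 6. Proof of Theorem 1

Let $P\subset[0,1]^2$ consist of $n\ge3$ points, and suppose its smallest triangle has area $\Delta>0$. For each $p\in P$, choose a nearest neighbour $p^*\in P\setminus\{p\}$, and let $\ell_p$ be the line through $p$ and $p^*$. For dyadic $r\le1$, put
$$P_r=\{p\in P:r\le|p-p^*|<2r\}.$$
These sets partition $P$. Each $P_r$ is $r$-separated, so $|P_r|\lesssim r^{-2}$.

Suppose $P_r$ is nonempty. In the graph with edges $\{p,p^*\}$, every subgraph has at most as many edges as vertices, so the graph is $3$-colourable. Thus $P_r$ contains an independent set $P'$ of size $N\ge|P_r|/3$.

For $p\in P_r$ and $q\in P\setminus\{p,p^*\}$, the triangle $pp^*q$ gives
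$$\Delta\le\tfrac12|p-p^*|\operatorname{dist}(q,\ell_p)\le r\operatorname{dist}(q,\ell_p).$$
Hence $\delta:=\Delta/(2r)$ is at most $1$, and Theorem 3 applies to the pairs $(p,\ell_p)$ with $p\in P'$. Since $Nr^2\lesssim1$,
$$N\lesssim(r/\Delta)^{3/2}\log^{30}\Big(2+\frac1{Nr^2}\Big)\lesssim(r/\Delta)^{3/2}(Nr^2)^{-1/4}.$$
Rearranging gives $N\lesssim\Delta^{-6/5}r^{4/5}$. Therefore
$$n=\sum_r|P_r|\lesssim\sum_{r\le\Delta^{3/7}}\Delta^{-6/5}r^{4/5}+\sum_{r>\Delta^{3/7}}r^{-2}\lesssim\Delta^{-6/7}.$$
That is, $\Delta\lesssim n^{-7/6}$. $\square$
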